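\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}

\def\GG{\mathfrak G}
\def\HH{\mathfrak H}
\def\mm{\mathfrak m}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cT{\mathcal T}
\def\cY{\mathcal Y}
\def\ol{\overline}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title[A Katz--Gabber theorem]{A Katz--Gabber theorem for reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a reductive group scheme over a commutative ring $R$. We show that,
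\'etale locally on $R$, every $G$--torsor over $R((t))$ comes from $R[t^{-1}]$,
whatever the characteristic and the ramification. Over a separably closed field,
perfect or not, this leads to a classification of torsors over the function field
of a curve, and of torsors over the affine line up to Zariski local isomorphism.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
{\small \tableofcontents}

\section{Introduction}

In characteristic $p$ the simplest curves already carry every kind of wild
ramification. By a theorem due to Harbater for $p$--groups \cite{Hb}, and to Katz
and Gabber in general \cite{K}, each finite Galois cover of the punctured disc
$\Spec k((t))$ is the germ of a cover of ${\bf G}_m$ which is tame at the other
puncture. Local questions can therefore be studied by global means. A Galois cover
is a torsor under a finite group, and the problem considered here is whether torsors
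under reductive groups extend in the same way.

The tame side of the problem is well understood. Let $G$ be a reductive group over
a field $k$ with separable closure $k_s$. Raghunathan and Ramanathan proved that a
$G$--torsor over ${\bf A}^1_k$ is constant if it becomes trivial over
${\bf A}^1_{k_s}$ \cite{RR}. Chernousov, Gille and Pianzola proved that
$H^1(k[t^{\pm1}],G)\to H^1(k((t)),G)$ is bijective in good characteristic
\cite{CGP1}; see \cite{RRR} for a recent proof for $\PGL_2$ in characteristic
$\neq2$.

Hypotheses of this kind are needed. If $k$ is separably closed of characteristic
$p$ and $b\in k\setminus k^p$, the cyclic algebra $[t^{-1},b)$ is Azumaya over
$k[t^{-1}]$ and is a division algebra over $k((t))$ (compare \cite{KOS}). The above
results leave open both the extension problem and the classification problem for
such \emph{wild} torsors. Brauer classes can be computed with differential forms,
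but this does not settle even the case of $\PGL_n$: extending the class of an
algebra is weaker than extending the algebra (see \S\ref{example}).

The same problem arises for loop groups, where the coefficients form an arbitrary
commutative ring $R$. There one has Gabber's formula
$$
{\rm Pic}\bigl(R((t))\bigr)\cong{\rm Pic}\bigl(R[t^{-1}]\bigr)\oplus
H^1_{\acute et}(R,\mathbb Z),
$$
proved for all $R$--tori by Bouthier and \v Cesnavi\v cius \cite{BC}. The last term
disappears \'etale locally on $R$. Our first main result carries this consequence
of the formula over to all reductive groups.

\begin{theorem}\label{main1}
Let $G$ be a reductive group scheme over a commutative ring $R$ and let $E$ be a
$G$--torsor over $R((t))$. There is a faithfully flat \'etale $R$--algebra $R'$ such
that $E_{R'((t))}$ comes from a $G$--torsor over $R'[t^{-1}]$. If $R$ is a strictly
henselian local ring, for instance a separably closed field, then
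$$
H^1\bigl(R[t^{-1}],G\bigr)\lra H^1\bigl(R((t)),G\bigr)
$$
is surjective.
\end{theorem}

Thus every torsor over the punctured disc is, locally on the base, the germ at
infinity of a torsor over the affine line. Over a field one can prescribe several
germs on any curve, and the solution is generically unique. This is our second main
result.

\begin{theorem}\label{main2}
Let $X$ be a smooth connected projective curve over a separably closed field $k$.
Let $K$ be its function field and let $K_v$ be the completion of $K$ at a closed
point $v$. For every reductive $K$--group $G$, localization is a bijection
$$
H^1(K,G)\;\xrightarrow{\ \sim\ }\;\bigoplus_{v}H^1(K_v,G),
$$
where the right hand side is the set of families whose components are almost all
trivial.
\end{theorem}

Some comments on the statements are in order. If $k$ is perfect, both sides of
Theorem~\ref{main2} are trivial by Steinberg's theorem. The content lies in the
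imperfect case, and $[k:k^p]$ may be infinite. The \'etale base change in
Theorem~\ref{main1} cannot be omitted, even when the Brauer group gives no
obstruction (\S\ref{example}). In particular, we do not obtain a classification
over fields which are not separably closed.

The injectivity in Theorem~\ref{main2} belongs to a familiar family of results. For
$\PGL_n$ it amounts to Grothendieck's theorem that $\Br(X)=0$ \cite[cor.~5.8]{Gr}.
It is also close to the local triviality theorems of Drinfeld--Simpson \cite{DS},
Heinloth \cite{He}, Gille--Parimala--Suresh \cite{GPS} and Bruneaux--Scavia
\cite{BSc}. We prove it directly, since we need it for groups with arbitrary wild
ramification. The main point of the paper is the existence statement in the two
theorems, which we have not found in the literature for wild torsors under
non-commutative connected groups.

The method is to start from the algebraic closure of $k$, where all the torsors in
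question are trivial. This solves the problem over a finite inseparable extension
$k'$. We regard $k'$ as the residue field of a point of affine space over $k$,
deform the solution around that point, and specialize at a rational point. The
deformation must be algebraic and not merely formal. We achieve this by correcting
only the positive powers of $t$, so that the poles stay bounded.

\medskip

Section~\ref{sec_loops} contains this correction procedure. In
section~\ref{sec_cohomology} we translate it into non-abelian cohomology, and in
section~\ref{sec_proof} we prove the two theorems. Section~\ref{sec_applications}
gives applications to flag varieties, division algebras, the affine line and
non-connected groups, and ends with the counterexample mentioned above.

\section{A normal form for loops}\label{sec_loops}

Throughout the paper we put $x=t^{-1}$, so that for any ring $R$
$$
R((t))=R[[t]][t^{-1}]=R[x]\oplus tR[[t]].
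$$
In this section $(R,\mm)$ is a complete noetherian local ring with residue field
$\kappa$, and $R_j=R/\mm^{j+1}$. We have $R((t))/\mm^{j+1}R((t))=R_j((t))$ and
$R[[t]]=\varprojlim R_j[[t]]$. The ring $\varprojlim R_j((t))$, on the other hand,
is in general larger than $R((t))$.

\begin{lemma}\label{algebraic}
Let $B$ be an $R[x]$--algebra which is free of finite rank as a module, and put
$\Lambda=B\otimes_{R[x]}R((t))$. Let $Y$ be an affine $B$--scheme, let
$f\in1+\mm[x]$, and let $y\in Y(\Lambda[1/f])$. Assume that for every $j$ the image
of $y$ in $Y(\Lambda/\mm^{j+1}\Lambda)$ belongs to $Y(B/\mm^{j+1}B)$. Then
$y\in Y(B[1/f])$.
\end{lemma}

\begin{proof}
The hypothesis makes sense because $f$ is a unit of $R_j[x]$. Let $\beta/f^e$, with
$\beta\in\Lambda$, be the value at $y$ of a function on $Y$. For every $j$ the image
of $\beta$ in $\Lambda/\mm^{j+1}\Lambda$ lies in $B/\mm^{j+1}B$. Expand $\beta$ in a
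basis of $B$ over $R[x]$. In each of its coordinates, the coefficients of the
positive powers of $t$ lie in $\bigcap_j\mm^j=0$. Hence $\beta\in B$, and $y$ takes
its values in the subring $B[1/f]$ of $\Lambda[1/f]$.
\end{proof}

The successive approximation in the next proof is the one used for the Cartan and
Birkhoff factorizations of matrices, and in patching \cite{HHK}. We apply it to a
point of a homogeneous space.

\begin{proposition}\label{normal}
Let $Y$ be a smooth affine $R[x]$--scheme with an action of $\GL_n$ such that
$$
\alpha:\GL_n\times Y\to Y\times Y,\qquad(g,y)\mapsto(gy,y),
$$
is smooth. Let $y\in Y(R((t)))$ be a point whose reduction modulo $\mm$ belongs to
$Y(\kappa[x])$. Then $hy\in Y(R[x])$ for some $h\in\GL_n(R[[t]])$.
\end{proposition}

\begin{proof}
We construct matrices $h_j\in1+tM_n(R[[t]])$, for $j\geq0$, such that
$h_j\equiv h_{j-1}$ modulo $\mm^j$ and such that the reduction of $h_jy$ modulo
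$\mm^{j+1}$ belongs to $Y(R_j[x])$. Take $h_0=1$.

Let $j\geq1$ and assume that $h_{j-1}$ is given. The ideal $I=\mm^j/\mm^{j+1}$ of
$R_j$ has square zero. Let $w\in Y(R_j((t)))$ be the reduction of $h_{j-1}y$. Modulo
$I$ it is a point of $Y(R_{j-1}[x])$. Since $Y$ is smooth, that point lifts to some
$z\in Y(R_j[x])$. The points $z$ and $w$ agree modulo $I$, so the smoothness of
$\alpha$ provides a matrix $\xi$ with entries in $I((t))$ such that $z=(1+\xi)w$.
Write $\xi=\xi_-+\xi_+$, where $\xi_-$ has entries in $I[x]$ and $\xi_+$ has entries
in $tI[[t]]$. As $I^2=0$, we get
$$
(1+\xi_+)\,w=(1-\xi_-)\,z\;\in\;Y(R_j[x]).
$$
Lift $\xi_+$ to a matrix $\eta$ with entries in $t\,\mm^j[[t]]$ and put
$h_j=(1+\eta)h_{j-1}$.

The $h_j$ converge to a matrix $h\in1+tM_n(R[[t]])$, which is invertible. Thus $hy$
is a point of $Y(R((t)))$, and it is congruent to $h_jy$ modulo $\mm^{j+1}$ for all
$j$. We conclude by Lemma~\ref{algebraic} with $B=R[x]$ and $f=1$.
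\end{proof}

\section{Extension of non-abelian cohomology classes}\label{sec_cohomology}

\subsection{Conventions}\label{conventions}
Reductive group schemes have connected fibres. All our group schemes are smooth and
affine, and cohomology is \'etale cohomology. The twist of $\GG$ by a torsor $E$ is
written ${}^E\GG$.

We call a group scheme $\GG$ over a ring $B$ \emph{admissible} if it is an extension
of a finite \'etale group scheme by a reductive one, and if it admits a closed
embedding into some $\GL_{n,B}$. This class is stable under base change, under
products, and under Weil restriction along a finite \'etale algebra which is free as
a module.

For an admissible $\GG\subset\GL_{n,B}$ the quotient $Y=\GL_n/\GG$ is a smooth
affine $B$--scheme \cite[th.~9.4.1, 9.7.6]{Al}. The morphism $\alpha$ of
Proposition~\ref{normal} is smooth, because its pull-back to the cover
$\GL_n\times\GL_n$ of $Y\times Y$ is a projection with fibre $\GG$. If $C$ is a
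$B$--algebra and $y\in Y(C)$, the fibre $E_y$ of $\GL_n\to Y$ over $y$ is a
$\GG$--torsor over $C$. The map $y\mapsto E_y$ identifies the orbit set
$\GL_n(C)\backslash Y(C)$ with the set of classes of $\GG$--torsors whose associated
$C$--module of rank $n$ is free \cite[III.3.2]{Gi}.

\subsection{Two known theorems}
The first one is due to Steinberg, and to Borel and Springer for imperfect fields
(\cite[8.6]{BSp}, \cite[III.2.3]{Se}).

\begin{theorem}\label{steinberg}
If $F$ is a $C_1$ field, then $H^1(F,G)=1$ for every reductive $F$--group $G$. In
particular all such groups are quasi-split.
\end{theorem}

By the theorems of Tsen and Lang, this applies to the function field of a curve over
an algebraically closed field and to its completions.

The second one is due to Bouthier and \v Cesnavi\v cius \cite[\S1.3, \S2.1]{BC}, and
extends a result of Gabber and Ramero. Let $R\{t\}$ be the henselization of $R[t]$
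along $(t)$.

\begin{theorem}\label{limit}
For any ring $R$ and any smooth affine group scheme $\GG$ over $R\{t\}[t^{-1}]$, the
map $H^1(R\{t\}[t^{-1}],\GG)\to H^1(R((t)),\GG)$ is bijective.
\end{theorem}

The formation of $R\{t\}$ commutes with filtered direct limits. Hence so does the
functor $R\mapsto H^1(R((t)),\GG)$.

\subsection{The functor of extensions}\label{functor}
Let $\GG$ be a smooth affine group scheme over $R[x]$ and let $E$ be a $\GG$--torsor
over $R((t))$. For an $R$--algebra $R'$ we set
$$
\cF_E(R')=\bigl\{\,\gamma\in H^1(R'[x],\GG)\ \bigm|\
\gamma_{R'((t))}=[E_{R'((t))}]\,\bigr\}.
$$
By Theorem~\ref{limit}, the functor $\cF_E$ commutes with filtered direct limits.

\begin{proposition}\label{hensel}
Assume that $R$ is a henselian local ring with residue field $\kappa$ and that $\GG$
is admissible. If $\cF_E(\kappa)\neq\emptyset$, then $\cF_E(R)\neq\emptyset$.
\end{proposition}

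\begin{proof}
\emph{The complete noetherian case.} Fix $\GG\subset\GL_n$ and let $M$ be the
projective $R((t))$--module of rank $n$ associated with $E$. Choose $M'$ with
$M\oplus M'$ free, say of rank $n+m$. The pair $(E,M')$ defines a torsor under
$\GG\times\GL_m\subset\GL_{n+m}$. It satisfies the hypothesis, since $M'$ becomes
free over the field $\kappa((t))$, and an extension of the pair yields an extension
of $E$. We may therefore assume that $M$ is free. Then $E=E_y$ for a point
$y\in Y(R((t)))$, where $Y=\GL_n/\GG$.

Finitely generated projective $\kappa[x]$--modules are free. By \S\ref{conventions},
the hypothesis therefore means that some $g\in\GL_n(\kappa((t)))$ carries the
reduction of $y$ into $Y(\kappa[x])$. The matrix $g$ is a product of elementary and
diagonal matrices, and each element $t^au$ of $\kappa((t))^\times$, with
$u\in\kappa[[t]]^\times$, lifts to a unit of $R((t))$. So $g$ lifts to
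$\GL_n(R((t)))$, and after translating $y$ by this lift we may assume $g=1$.
Proposition~\ref{normal} now gives $h$ with $hy\in Y(R[x])$. The torsor $E_{hy}$
over $R[x]$ extends $E$.

\smallskip

\noindent\emph{The general case.} Write $R=\varinjlim R_i$, where the $R_i$ are the
henselizations of the finitely generated subrings of $R$ at the primes lying under
the maximal ideal. Then $\kappa$ is the limit of their residue fields. For large $i$
the group $\GG$ descends to an admissible group scheme over $R_i[x]$, and $E$
descends to $R_i((t))$ by Theorem~\ref{limit}. After increasing $i$, the functor
$\cF_E$ has a point over the residue field of $R_i$. By the first case it has a
point over the completion of $R_i$. Since $\cF_E$ commutes with filtered direct
limits, Artin approximation \cite[th.~1.12]{Ar} gives a point over $R_i$, hence
over $R$.
\end{proof}

\subsection{Inseparable descent}
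Let $k$ be a separably closed field and $\ol k$ an algebraic closure. Recall that a
non-empty geometrically reduced $k$--scheme of finite type has a $k$--point.

\begin{proposition}\label{descent}
Let $\GG$ be an admissible group scheme over $k[x]$ and let $E$ be a $\GG$--torsor
over $k((t))$. If $\cF_E(\ol k)\neq\emptyset$, then $\cF_E(k)\neq\emptyset$.
\end{proposition}

\begin{proof}
We have $\cF_E(k')\neq\emptyset$ for some finite extension $k'$ of $k$. Write
$k'=k[s_1,\dots,s_r]/\mathfrak n$ and let $R$ be the henselization of
$k[s_1,\dots,s_r]$ at the maximal ideal $\mathfrak n$. Proposition~\ref{hensel},
applied to $E_{R((t))}$, shows that $\cF_E(R)\neq\emptyset$. Now $R$ is a filtered
direct limit of non-zero smooth $k$--algebras, so $\cF_E(C)\neq\emptyset$ for one
such algebra $C$. Any $k$--point of $\Spec C$ gives an element of $\cF_E(k)$.
\end{proof}

For a curve $X$ as in Theorem~\ref{main2}, each closed point $v$ has exactly one
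point of $X_{\ol k}$ above it. We write $O_v\subset K_v$ and $\ol O_v\subset\ol K_v$
for the completed local rings at these two points and their fraction fields. The
ring $O_v$ is strictly henselian. Hence smooth torsors over $O_v$ are trivial and
reductive $O_v$--group schemes are split.

\begin{corollary}\label{curve}
Let $U\subset X$ be an open subset which is finite \'etale over ${\bf A}^1_k$, and
let $\GG$ be an admissible $U$--group scheme. A family
$(\gamma_v)\in\prod_{v\notin U}H^1(K_v,\GG)$ comes from $H^1(U,\GG)$ as soon as its
image in $\prod_{v\notin U}H^1(\ol K_v,\GG)$ comes from $H^1(U_{\ol k},\GG)$.
\end{corollary}

\begin{proof}
Write $U=\Spec A$ with $A$ finite \'etale over $k[x]$. The Weil restriction
$\HH=R_{A/k[x]}(\GG)$ is admissible. By Shapiro's lemma \cite[XXIV.8]{SGA3} we have
$H^1(C,\HH)=H^1(A\otimes_{k[x]}C,\GG)$, functorially in the $k[x]$--algebra $C$.
Moreover
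$$
A\otimes_{k[x]}k((t))=\prod_{v\notin U}K_v,\qquad
A\otimes_{k[x]}\ol k((t))=\prod_{v\notin U}\ol K_v .
$$
So the assertion is Proposition~\ref{descent} for $\HH$.
\end{proof}

\section{Proof of Theorems~\ref{main1} and~\ref{main2}}\label{sec_proof}

\subsection{Proof of Theorem~\ref{main1}}
We use the functor $\cF_E$ for $\GG=G_{R[x]}$. Assume first that $R$ is strictly
henselian with residue field $\kappa$. Then $G$ is split, so $\GG$ is admissible.
By Theorem~\ref{steinberg} the torsor $E$ becomes trivial over $\ol\kappa((t))$, so
$\cF_E(\ol\kappa)$ contains the trivial class. Proposition~\ref{descent} gives
$\cF_E(\kappa)\neq\emptyset$, and Proposition~\ref{hensel} gives
$\cF_E(R)\neq\emptyset$.

For an arbitrary $R$, it follows that $\cF_E$ has a point over the strict
henselization at each prime, and therefore over an affine \'etale neighbourhood of
that prime. Finitely many of these neighbourhoods cover $\Spec R$. We take for $R'$
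the product of their rings. \qed

\subsection{Surjectivity in Theorem~\ref{main2}}
A $G$--torsor over $K$ spreads out, together with $G$, to a dense open subset of
$X$, and it is then trivial over $K_v$ for every $v$ in this subset. So the map of
the theorem is well defined. In characteristic zero both sides are trivial by
Theorem~\ref{steinberg}. Assume that $k$ has characteristic $p>0$.

Let $(\gamma_v)$ be given. Choose a dense affine open $U_0\subset X$ such that
$\gamma_v=1$ for $v\in U_0$ and such that $G$ extends to a closed reductive subgroup
scheme $\GG$ of $\GL_{n,U_0}$. We shrink $U_0$ by a classical trick of Abhyankar.
Let $u:X\to{\bf P}^1_k$ be a finite separable morphism. There is a non-zero
polynomial $P$ such that the preimage $U$ of $V=\{P\neq0\}\subset{\bf A}^1_k$ is
contained in $U_0$ and is \'etale over $V$. The function
$$
x=u+P(u)^{-p}
$$
on ${\bf P}^1_k$ has its poles exactly at the points outside $V$, and $dx=du$. Hence
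$x:V\to{\bf A}^1_k$ is finite \'etale, and so is $U\to{\bf A}^1_k$.

The $\gamma_v$ become trivial over the fields $\ol K_v$ by Theorem~\ref{steinberg}.
Corollary~\ref{curve} thus provides a $\GG$--torsor over $U$ with class $\gamma_v$
at every $v\notin U$. At $v\in U$ this torsor is trivial, as is $\gamma_v$. \qed

\medskip

For the injectivity we need weak approximation over $\ol K=K\otimes_k\ol k$. This is
standard, and we recall the argument.

\begin{lemma}\label{weak}
Let $S$ be a finite set of closed points of $X$. Then $G(\ol K)$ is dense in
$\prod_{v\in S}G(\ol K_v)$.
\end{lemma}

\begin{proof}
The group $G_{\ol K}$ is quasi-split, so its big cell is the product of an affine
space and a torus $T$. As $G$ is smooth and connected, the $\ol K_v$--points of the
big cell are dense in $G(\ol K_v)$. It thus suffices to treat $T$. Choose an exact
sequence of tori $1\to T'\to Q\to T\to1$ with $Q$ quasi-trivial. Weak approximation
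holds for $Q$, which is open in an affine space, and $Q(\ol K_v)\to T(\ol K_v)$ is
onto because $H^1(\ol K_v,T')=1$.
\end{proof}

\subsection{Injectivity in Theorem~\ref{main2}}
The isomorphisms between two $G$--torsors form a torsor under a twisted form of $G$.
So it is enough to prove the following: \emph{a torsor $Y$ under a reductive
$K$--group $G$ has a $K$--point if $Y(K_v)\neq\emptyset$ for all $v$.}

Choose a non-empty finite set $S$ of closed points such that, over $X\setminus S$,
the group $G$ extends to a reductive group scheme and $Y$ extends to a torsor $\cY$.

\smallskip

\noindent\emph{Step 1: a point over an inseparable extension.}
Let $v\in S$. Take an affine $O_v$--model of finite type of $Y_{K_v}$ in which a
given $K_v$--point is integral, apply N\'eron's smoothening process
\cite[\S3.1, th.~3]{BLR}, and pass to an affine neighbourhood of that point. We
obtain a smooth affine $O_v$--scheme $Z_v$ with $Z_v(O_v)\neq\emptyset$, whose
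generic fibre $\Omega_v$ is open in $Y_{K_v}$. Put $\delta_v=1$.

The set $Z_v(\ol O_v)$ is non-empty and open in $Y(\ol K_v)$, and
$Y_{\ol K}\cong G_{\ol K}$ by Theorem~\ref{steinberg}. By Lemma~\ref{weak} there is
$y_0\in Y(\ol K)$ lying in $Z_v(\ol O_v)$ for all $v\in S$. It is defined over
$K\otimes_kk'$ for a finite, necessarily purely inseparable, extension $k'$ of $k$.
The rings $O'_v=O_v\otimes_kk'$ are the completed local rings of the smooth curve
$X_{k'}$, and we denote their fraction fields by $K'_v$. We have
$y_0\in Z_v(O'_v)$ for $v\in S$.

Choose a finite set $\Sigma\supsetneq S$ of closed points outside of which $y_0$ is
a section of $\cY$. Write $X\setminus\Sigma=\Spec A$, so that
$y_0\in\cY(A\otimes_kk')$.

\smallskip

\noindent\emph{Step 2: charts at the poles.}
Let $v\in\Sigma\setminus S$. The group $G_{K_v}$ is split and
$Y_{K_v}\cong G_{K_v}$. The big cell is a principal open subset of an affine space
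${\bf A}^d_{K_v}$. Its translates by $G(K_v)$ cover $G_{K_v}$, since $G(K_v)$ is
Zariski dense. So $y_0$ lies in an open subset $\Omega_v$ of $Y_{K_v}$ which is
isomorphic to $\{\delta_v\neq0\}\subset{\bf A}^d_{K_v}$ for some polynomial
$\delta_v$. Put $Z_v={\bf A}^d_{O_v}$. After multiplying the coordinates by a power
of a uniformizer $\pi_v$, we have $y_0\in Z_v(O'_v)$.

For every $v\in\Sigma$ we now have a smooth affine $O_v$--scheme $Z_v$, and
$\Omega_v$ is both an open subset of $Y_{K_v}$ and the subset $\{\delta_v\neq0\}$ of
the generic fibre of $Z_v$.

Let $T$ and $T_v$ be the pull-backs by $y_0$ of the relative tangent sheaves of
$\cY$ and $Z_v$. Then $T$ is a projective $A\otimes_kk'$--module and $T_v$ is an
$O'_v$--lattice in $T\otimes K'_v$. These data define a vector bundle $\cT$ on
$X_{k'}$, and $H^1(X_{k'},\cT)$ is the cokernel of
\begin{equation}\label{cech}
T\oplus\bigoplus_{v\in\Sigma}T_v\lra\bigoplus_{v\in\Sigma}T\otimes K'_v .
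\end{equation}
Fix $w\in\Sigma\setminus S$. Multiplying the coordinates at $w$ by $\pi_w^c$
replaces $T_w$ by $\pi_w^{-c}T_w$, so it twists $\cT$ by the $c$-th power of an
ample line bundle. We take $c$ large enough for \eqref{cech} to be surjective.

\smallskip

\noindent\emph{Step 3: formal deformation.}
Write $k'=k[s_1,\dots,s_r]/\mathfrak n$, let $(R,\mm)$ be the completion of
$k[s_1,\dots,s_r]$ at $\mathfrak n$, and put $R_j=R/\mm^{j+1}$. We claim that $y_0$
lifts to compatible systems of points
$$
y_j\in\cY(A\otimes_kR_j),\qquad z_{v,j}\in Z_v(O_v\otimes_kR_j)\quad(v\in\Sigma)
$$
such that $y_j$ and $z_{v,j}$ define the same point of $\Omega_v(K_v\otimes_kR_j)$.

Suppose that they are given for $j-1$, and put $I=\mm^j/\mm^{j+1}$. By smoothness
$y_{j-1}$ and $z_{v,j-1}$ can be lifted. Their lifts form torsors under
$T\otimes_{k'}I$ and $T_v\otimes_{k'}I$ respectively. Over $K_v\otimes_kR_j$, which
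is an artinian local ring with residue field $K'_v$, both lifts factor through
$\Omega_v$, and they differ by an element of $(T\otimes K'_v)\otimes_{k'}I$. Since
\eqref{cech} is surjective, the lifts can be changed so that all these differences
vanish. This proves the claim.

\smallskip

\noindent\emph{Step 4: algebraization.}
By Noether normalization $A$ is finite, hence free, over a polynomial ring $k[x]$.
Put $t=x^{-1}$. Each $O_v$ with $v\in\Sigma$ is then finite free over $k[[t]]$, so
that
$$
O_{v,R}:=\varprojlim_j\,O_v\otimes_kR_j=O_v\otimes_{k[[t]]}R[[t]].
$$
With $B=A\otimes_kR$ we get
$\prod_{v\in\Sigma}O_{v,R}[t^{-1}]=B\otimes_{R[x]}R((t))=:\Lambda$.

As $Z_v$ is affine, the $z_{v,j}$ define a point $z_v\in Z_v(O_{v,R})$. The element
$\delta=(\delta_v(z_v))_{v}$ of $\Lambda$ is a unit modulo $\mm$, so its norm in
$R((t))$ is non-zero modulo $\mm$. By Weierstrass preparation this norm is the
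product of a unit of $R((t))$ and a polynomial $f\in1+x\,\mm[x]$. Hence $\delta$ is
invertible in $\Lambda[1/f]$. Over that ring each $z_v$ factors through $\Omega_v$,
and together they give a point $y\in\cY(\Lambda[1/f])$. The reduction of $y$ modulo
$\mm^{j+1}$ is $y_j$. By Lemma~\ref{algebraic} we have $y\in\cY(B[1/f])$.

\smallskip

\noindent\emph{Step 5: specialization.}
There is a finitely generated $k$--subalgebra $C\subset R$ such that $f\in C[x]$ and
$y\in\cY((A\otimes_kC)[1/f])$. For each finite extension $k''$ of $k$, the ring
$R\otimes_kk''$ is a completion of the regular ring $k''[s_1,\dots,s_r]$, hence is
reduced. So $C$ is geometrically reduced, and there is a $k$--homomorphism
$C\to k$. It sends $f$ to a polynomial with constant term $1$, which is invertible
in $K$. It therefore sends $y$ to a point of $Y(K)$. \qed

\section{Applications}\label{sec_applications}

Except in \S\ref{example}, the field $k$ is separably closed and $K=k(X)$ is as in
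Theorem~\ref{main2}.

\subsection{Flag varieties and division algebras}
Combining the two halves of Theorem~\ref{main2} gives local--global principles for
reductions of structure group.

\begin{corollary}\label{flag}
{\rm (1)} Let $Y$ be the variety of parabolic subgroups of a given type of a
reductive $K$--group. If $Y(K_v)\neq\emptyset$ for all $v$, then
$Y(K)\neq\emptyset$.

\smallskip

\noindent{\rm (2)} The index of a central simple $K$--algebra is the least common
multiple of its local indices.

\smallskip

\noindent{\rm (3)} Every central simple algebra over $k((t))$ is obtained by base
change from an Azumaya algebra over $k[t^{-1}]$.
\end{corollary}

\begin{proof}
(1) We may write $Y=E/P$, where $E$ is a torsor under a quasi-split adjoint
$K$--group $G$ and $P\subset G$ is parabolic. Let $M$ be a Levi subgroup of $P$. Over
a field $F\supset K$, the variety $Y$ has a point if and only if $[E_F]$ comes from
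$H^1(F,M)$. Choose such preimages over all the $K_v$, taking the trivial one whenever
$E_{K_v}$ is trivial. By surjectivity for $M$ they come from a class in $H^1(K,M)$.
By injectivity for $G$ this class maps to $[E]$.

\smallskip

\noindent(2) Let $D$ have degree $m$ and let $n$ be the least common multiple of its
local indices. Then $n$ divides the index of $D$. By surjectivity for $\PGL_n$ there
is an algebra $D'$ of degree $n$ which is everywhere locally Brauer equivalent to
$D$. By injectivity for $\PGL_m$ we have $D\cong M_{m/n}(D')$.

\smallskip

\noindent(3) This is Theorem~\ref{main1} for $\PGL_n$.
\end{proof}

\subsection{Torsors over the affine line}
Over $k$, the theorem of Raghunathan and Ramanathan applies only to the trivial
torsor. We can now describe the others. The passage from generic classes to Zariski
classes in (1) below is the one made in \cite[\S5.1]{CGP2} for Laurent polynomial
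rings in characteristic zero.

\begin{theorem}\label{line}
Let $G$ be a reductive $k$--group.

\smallskip

\noindent{\rm (1)} Taking the germ at infinity is a bijection from the set of
$G$--torsors over $k[x]$, up to Zariski local isomorphism, onto $H^1(k((t)),G)$.

\smallskip

\noindent{\rm (2)} Assume that $G$ is almost simple and simply connected. If $E$ is
a $G$--torsor over $k((t))$ such that ${}^EG$ is isotropic, then its extension to
$k[x]$ is unique up to isomorphism.
\end{theorem}

\begin{proof}
(1) Surjectivity is Theorem~\ref{main1}. Torsors over $k[x]$ are trivial at all
finite places of $K=k(x)$. So two of them with the same germ at infinity are
isomorphic over $K$, by Theorem~\ref{main2}. They are then Zariski locally
isomorphic, because a generically trivial torsor under a reductive group scheme over
a regular local ring containing an infinite field is trivial \cite{FP}.

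\smallskip

\noindent(2) Let $\cE$ be an extension of $E$, and put $\HH={}^{\cE}G$ and
$H=\HH_K$. By (1) we must show that generically trivial $\HH$--torsors over $k[x]$
are trivial. We follow Harder's strong approximation argument \cite[\S2]{Ha}. These
torsors are classified by the double cosets
$H(K)\backslash H(\mathbb A)/\prod_v\HH(O_v)$, where $v$ runs over the finite places
and $\mathbb A$ is the corresponding ring of ad\`eles. It suffices to see that
$H(K)$ is dense in $H(\mathbb A)$.

The inner form $H$ is isotropic at infinity and split at all other places. By
Corollary~\ref{flag} it has a pair of opposite proper parabolic $K$--subgroups. Their
unipotent radicals $U^\pm$ are affine spaces, so $U^\pm(K)$ is dense in
$U^\pm(\mathbb A)$. For finite $v$ the group $H_{K_v}$ is split, almost simple and
simply connected, so $H(K_v)$ is generated by $U^+(K_v)$ and $U^-(K_v)$. The closure
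of $H(K)$ is thus a subgroup containing every $H(K_v)$, and it equals
$H(\mathbb A)$.
\end{proof}

\subsection{The non-connected case}
As for finite groups, one has to allow tame ramification at a second point.

\begin{theorem}\label{nonconnected}
Let $G$ be a smooth affine $k$--group whose neutral component $G^0$ is reductive.
Every $G$--torsor $E$ over $k((u))$ extends to a $G$--torsor over $k[u^{\pm1}]$ which
becomes trivial over $k((u^{-1/m}))$ for some integer $m$ invertible in $k$.
\end{theorem}

\begin{proof}
We first work over $\ol k$. Put $F=\ol k((u))$. By Theorem~\ref{steinberg} and
twisting, the map $H^1(F,G)\to H^1(F,G/G^0)$ is injective. Some finite subgroup
$\Gamma\subset G(\ol k)$ meets every component \cite[th.~1.1]{Br}. The absolute
Galois group of $F$ has cohomological dimension one, hence is projective
\cite[I.5.9]{Se}. So the class of $E/G^0$ lifts to $H^1(F,\Gamma)$, and therefore
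$E_F$ is induced by a $\Gamma$--torsor. By the Katz--Gabber theorem
\cite[th.~1.4.1]{K}, the latter extends to a $\Gamma$--torsor over
$\ol k[u^{\pm1}]$ which is tame at $u=\infty$. The germ at infinity of the resulting
$G$--torsor is induced from the Kummer torsor of $m$-th roots of $u$ by a
homomorphism $\phi:\mu_m\to G_{\ol k}$, with $m$ invertible in $k$. In
characteristic zero we are done.

Assume that $k$ has characteristic $p$. The $k$--scheme of homomorphisms
$\mu_m\to G$ is smooth, and over $\ol k$ the conjugacy classes are open in it
\cite[XI.4, XI.5]{SGA3}. Its $k$--points are dense, so $\phi$ is conjugate to a
homomorphism defined over $k$. Both germs, at $0$ and at $\infty$, are now defined
over $k$. Since $u+u^{-p}$ is a finite \'etale map ${\bf G}_m\to{\bf A}^1$, we
conclude by Corollary~\ref{curve}.
\end{proof}

\begin{corollary}
Every reductive group over $k((u))$ extends to a reductive group scheme over
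$k[u^{\pm1}]$.
\end{corollary}

\begin{proof}
Such a group is a twist of a split $k$--group $G$ by a torsor under
$G_{ad}\rtimes\Gamma$, for some finite group $\Gamma$ of pinned automorphisms of
$G$. Apply Theorem~\ref{nonconnected} to this torsor.
\end{proof}

\subsection{Torsors over Laurent series rings}
The following consequence of Theorem~\ref{main1} requires neither regularity nor
finiteness of the coefficient ring, and it allows mixed characteristic.

\begin{corollary}
Let $R$ be a strictly henselian local domain whose fraction field $L$ is perfect,
and let $G$ be a reductive $R$--group scheme. Every $G$--torsor over $R((t))$ becomes
trivial over $R((t))[1/a]$ for some non-zero $a\in R$.
\end{corollary}

\begin{proof}
Extend the torsor to a torsor $\cE$ over $R[x]$. Over $\ol L[x]$ it is generically
trivial by Theorem~\ref{steinberg}, so it reduces to a Borel subgroup and is trivial.
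By \cite{RR}, the torsor $\cE_{L[x]}$ is constant. Its fibre at $x=0$ comes from $R$,
hence is trivial. So $\cE$ is trivial over $R[1/a][x]$ for some $a\neq0$.
\end{proof}

\subsection{An algebra which does not extend}\label{example}
Let $k=\mathbb F_2(c_1,c_2,b_1,b_2)$ be a rational function field in four variables.
We denote by $[a,b)$ the quaternion algebra with generators $i,j$ and relations
$i^2+i=a$, $j^2=b$, $ji=(i+1)j$. Consider the algebra
$$
D=\bigl[\,c_1t^{-2}+c_2t^{-4},\ (1+b_1t^2)(1+b_2t^2)\,\bigr)
$$
over $k((t))$. We show that its Brauer class extends to $k[x]$, whereas $D$ itself
does not.

The class of $[a,b)$ depends only on the differential form $a\,db/b$, and it does so
additively \cite[\S9.2]{GS}. It vanishes if $a\in tk[[t]]$, by Hensel's lemma. Now
$$
\frac{d(1+b_nt^2)}{1+b_nt^2}=(b_nt^2+b_n^2t^4+\cdots)\,\frac{db_n}{b_n}
\qquad(n=1,2).
$$
Setting $a_n=c_1b_n+c_2b_n^2$, we see that $[D]$ is the image of
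$$
\theta=[a_1+c_2b_1x^2,\,b_1)+[a_2+c_2b_2x^2,\,b_2)\;\in\;\Br(k[x]).
$$

The map $\Br(k[x])\to\Br(k((t)))$ is injective. Indeed, an Azumaya algebra which
splits over $k((t))$ can be glued with a matrix algebra over $k[[t]]$. This gives a
class in $\Br({\bf P}^1_k)=\Br(k)$ which vanishes at infinity, hence is zero.

If $D$ extended to a quaternion algebra over $k[x]$, that algebra would therefore
have class $\theta$, and the value of $\theta$ at $x=0$ would have index at most $2$.
But $k=\mathbb F_2(a_1,a_2,b_1,b_2)$, so this value is the class of the generic
biquaternion algebra $[a_1,b_1)\otimes[a_2,b_2)$, which is a division algebra.

\end{document}
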